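\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\usepackage[capitalize,noabbrev]{cleveref}
\usepackage{algorithm,algpseudocode}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}

\title{Tight Space Bounds for Predicting with Experts\\ against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tradeoff between space and regret for predicting a binary sequence over $T$ days with the advice of $n$ experts, when the adversary sees the algorithm's past predictions. With $S$ bits of memory, the optimal regret is $\tilde\Theta(\min\{T,\sqrt{nT/S}+T\sqrt{n/S^3}\})$. Over long horizons, $\tilde\Theta(n^{1/3})$ bits are therefore necessary and sufficient for regret that is a small constant fraction of $T$. The best previous algorithm \cite{PR23} needs about $\sqrt n$ bits, and the previous lower bounds for randomized prediction left open that polylogarithmic space is enough. More generally, if the experts recommend one of $L$ actions, the last term becomes $T\sqrt{n\min\{L,S\}/S^3}$.
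\end{abstract}

\section{Introduction}
Predicting a binary sequence from expert advice is one of the basic problems of online learning \cite{LW94}. Every day, each of $n$ experts guesses a bit. The algorithm sees these guesses and makes its own, and then the true bit is revealed. Over $T$ days, the multiplicative weights update (MWU) algorithm makes only $O(\sqrt{T\log n})$ more mistakes than the best expert, and it does so even if the sequence reacts to its predictions. It also keeps one counter per expert. A recent line of work asks how much of this guarantee survives with $S\ll n$ bits of memory.

For an \emph{oblivious} adversary, who fixes the input in advance, the question is settled. Srinivas, Woodruff, Xu and Zhou \cite{SWXZ22} proved a regret lower bound of $\Omega(\sqrt{nT/S})$. Peng and Zhang \cite{PZ23} gave the first algorithm with sublinear space and regret on general inputs, and Aamand, Chen, Nguy\~{\^e}n and Silwal \cite{ACNS23} improved its regret to $\tilde O(n^2T^{1/(1+\delta)})$ in space $n^\delta$. Peng and Rubinstein \cite{PR23} matched the lower bound up to logarithmic factors. Thus polylogarithmic space is enough once $T$ is somewhat larger than $n$.

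For an \emph{adaptive} adversary, Peng and Rubinstein showed that about $\sqrt n$ bits are necessary and sufficient, provided that the algorithm must announce every day \emph{which expert} it follows. Their lower bound depends on this, since their adversary punishes the experts it has heard named. An algorithm that predicts a bit names nobody, and it can blend the advice of many experts before it speaks. Woodruff, Zhang and Zhou \cite{WZZ23} studied the adaptive prediction problem, and resolved it for deterministic algorithms. For randomized algorithms the space needed has been known only to lie between polylogarithmic and $\tilde O(\sqrt n)$.

We show that the answer is $\tilde\Theta(n^{1/3})$, and we find the whole tradeoff between space, regret and horizon.

\subsection{Our Results}
We work in a setting that contains both models above; details are in \cref{sec:prelim}. On day $t$, expert $i$ recommends an action $a_t(i)\in[L]$. The algorithm reads the recommendations and plays an action $z_t\in[L]$, after which the losses $c_t:[L]\to[0,1]$ are revealed. The adversary chooses $a_t$ and $c_t$ knowing $z_1,\dots,z_{t-1}$. The regret is $\sum_t c_t(z_t)-\min_i\sum_t c_t(a_t(i))$. Binary prediction is the case where $L=2$ and $c_t$ is the indicator of a mistake.

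\begin{restatable}{theorem}{mainthm}\label{thm:main}
There is a constant $C$ such that, for $2\le L\le n$ and $\log^C(nT)\le S\le n/500$, the optimal expected regret of an algorithm with $S$ bits of memory against an adaptive adversary is
\[
\tilde\Theta\left(\min\left\{T,\ \sqrt{\frac{nT}{S}}+T\sqrt{\frac{n\min\{L,S\}}{S^3}}\right\}\right).
\]
The upper bound holds with probability $1-1/\mathrm{poly}(nT)$. The lower bound loses no logarithmic factors, holds for all $1\le S\le n/500$, and for $L=2$ holds for binary prediction.
\end{restatable}

Solving for $S$ when $L=2$ gives the following.

\begin{corollary}\label{cor:binary}
There is a constant $c>0$ such that the following holds for every fixed $\alpha>0$. If $n^{-1+\alpha}\le\eps\le c$ and $(n/\eps^2)^{2/3}\le T\le n^{O(1)}$, then the space needed for binary prediction with expected regret $\eps T$ against an adaptive adversary is $\tilde\Theta\big((n/\eps^2)^{1/3}\big)$.
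\end{corollary}

The previous upper bound in this regime was $\tilde O(\sqrt n/\eps)$ \cite{PR23}. \cref{thm:main} also says when adaptivity starts to matter. The oblivious rate $\sqrt{nT/S}$ is attainable for about $S^2/\min\{L,S\}$ days, and after that the average regret stops improving. For binary prediction this is $S^2$ days, while the algorithm of \cite{PR23} keeps the oblivious rate for $S$ days.

\section{Technical Overview}\label{sec:overview}
This section is informal. We take $L=2$ and ignore logarithmic factors.

\subsection{Where the exponent comes from}
Suppose that $N$ experts are better than the rest by $\eps$ per day, where $N$ is a little larger than $S$, so that the algorithm cannot remember them all. It can test $S$ candidates at a time, and a test takes $1/\eps^2$ days. It therefore finds about $\eps^2SN/n$ good experts per day.

Meanwhile the adversary tries to learn which good experts are in use, in order to spoil them for a while. If the predictions blend $k\le S$ good experts, then each has correlation about $1/k$ with the output, and this becomes visible after $k^2$ days. So the algorithm loses at least $1/S$ good experts per day. The two rates balance at $\eps^2S^3=n$.

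\subsection{Hiding the random bits}
A standard defense against adaptivity is to aggregate $k$ independent copies of an oblivious algorithm, which hides their randomness for about $k^2$ days \cite{HKMMS20}. An oblivious algorithm with tiny memory needs $n$ days to catch up with the best expert, so this again gives $k=\sqrt n$. We ask for less from the copies. They only have to compete with the $k$-th best expert, which takes $n/k$ days. Now $k^2\ge n/k$ suffices.

We aggregate by taking the proposal of a uniformly random copy, with no added noise. This reveals $1/k^2$ nats per day about an \emph{average} copy, but it can reveal much more about a copy that is often outvoted. To limit the damage, every copy starts fresh oblivious runs on every dyadic interval. When the adversary defeats the runs on one interval, the copy falls back on the two halves, where the adversary has to pay again. The outcome is a \emph{base action} $u_t$ such that on any interval $I$, at most $n|I|/x^2$ experts beat it by $x$.

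\subsection{Finding the exceptional experts}
In a phase of $B=k^2$ days, at most $k$ experts beat the base action by $\lambda=\sqrt{nB/k}$. We have room to keep all of them for the rest of the phase, if we can find them in time.

For this we use \emph{tokens}. A token watches one expert from one starting day, and dies as soon as that expert's lead over the base action falls behind a fixed slope. We store a random $1/\lambda$ fraction of the tokens. The guarantee for the base action implies that only about $k$ stored tokens are alive at any time. An expert with a lead of $3\lambda$ has at least $\lambda$ tokens that survived until their own lead reached $\lambda$, so one of these was stored, and we then \emph{promote} the expert. A token has no effect on the predictions before that moment, so the adversary cannot aim at it.

\subsection{An adversary that hears one bit per day}
The lower bound uses a fingerprinting identity: the algorithm's advantage over guessing equals a sum of \emph{scores}, one per good expert, and the adversary can observe these scores. Lowering the quality of an expert as its score grows keeps the total advantage small. The difficulty is to show that some expert remains good, and there are two obstacles.

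First, the algorithm sees all the advice, so it can raise the scores of experts it knows nothing about, for example by following the majority. We put the experts in opposite pairs and let quality rise when the score falls. An algorithm that does not know which member of a pair is good then helps it as often as it hurts it.

Second, the same experts must be good throughout, so the algorithm starts each epoch with $S$ bits of information about them. One bit, such as a parity, may say a lot about every good expert given all the others. We switch off a fresh random half of the good experts in each epoch. This breaks such correlations, and it also gives us a null world in which to measure what the algorithm learns during the epoch.

\section{Related Works}\label{sec:related}
\paragraph{Comparison with \cite{PR23} and \cite{WZZ23}}
These are the closest works. When the chosen expert is announced, \cite{PR23} achieve regret $\tilde O(\sqrt{nT/S}+T\sqrt n/S)$, and show that average regret $\eps$ requires roughly $\sqrt{n/\eps}$ space. We borrow two outlines from that paper. Its algorithm also combines a procedure that competes with a quantile of the experts with a pool for the rare experts who beat that procedure. Its lower bound also uses more good experts than the algorithm can remember, and attacks them in epochs. We carry out both outlines by different means. We also use the oblivious algorithm of \cite{PR23} as a black box.

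For binary prediction, \cite{WZZ23} give a tight tradeoff for deterministic algorithms. They also use differential privacy to obtain a robust randomized algorithm, under the assumption that the best expert makes few mistakes. We make no assumption on the best expert. For randomized prediction algorithms whose memory is hidden from the adversary, we know of no earlier lower bound beyond the oblivious one of \cite{SWXZ22}.

\paragraph{Oblivious adversaries}
Our tokens descend from the stay and evict analysis of \cite{PZ23,ACNS23}, which asks whether the best expert would survive if it were sampled on a given day. Running a learner at every time scale also appears in \cite{ACNS23,PR23}. Interval regret and limited feedback in small space are studied in \cite{BGWWZ26}. The rule by which a copy combines its runs is the sleeping experts update of \cite{BM07,DGS15}.

\paragraph{Adaptive data analysis}
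Hiding a streaming algorithm's randomness among independent copies is due to \cite{HKMMS20}. Our leave-one-out bound follows \cite{FS18}, and the observation that answering from one random sample needs no added noise is from \cite{Blanc23}. Fingerprinting \cite{Tardos03} was used against adaptive queries in \cite{HU14,SU15}, and the form based on integration by parts comes from \cite{SU15,DSSUV15}. These attacks were used in \cite{KMNS21} to separate oblivious from adaptive streaming on a problem designed for the purpose. Our bound on the information gained in one day follows the hide-and-seek argument of \cite{Shamir14}; see also \cite{BGMNW16}.

\section{Preliminaries}\label{sec:prelim}
\paragraph{Query Model}
On day $t$ the algorithm may read the advice $a_t\in[L]^n$ before it plays $z_t$. Afterwards it may read both $a_t$ and $c_t$. We write $\ell_t(i)=c_t(a_t(i))$ for the loss of expert $i$.

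\paragraph{Memory/Space Model}
An algorithm uses space $S$ if the state it carries from one day to the next has at most $S$ bits. The day number, private random bits and computation within a day are free. The lower bound uses nothing else about the algorithm. Our own algorithm does not exploit the free computation: outside the black box of \cref{lem:pr}, it only looks at experts whose names it has stored.

\paragraph{Adversary Model}
The adversary chooses $a_t$ and $c_t$ at the start of day $t$, as a function of $z_1,\dots,z_{t-1}$ and its own randomness. It does not see the algorithm's state or random bits.

\paragraph{Other Notation}
Let $\Lambda=\log_2(4nT)$. The notations $\tilde O$ and $\tilde\Theta$ hide powers of $\Lambda$. \emph{With high probability} means with probability at least $1-2^{-\gamma\Lambda}$ for any desired constant $\gamma$, on which other constants may depend. We write $(s,t]=\{s+1,\dots,t\}$, and call an interval \emph{dyadic} if it has the form $(j2^h,(j+1)2^h]$. For a vector $v$, its coordinatewise positive part is $v_+$. Note that $v\mapsto\|v_+\|_2$ is subadditive.

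Entropy, mutual information and $\KL$ divergence are in nats. We use the chain rule and Pinsker's inequality $\TV(P,Q)\le\sqrt{\KL(P\|Q)/2}$. Applying the Donsker--Varadhan inequality $\E_Pf\le\KL(P\|Q)+\ln\E_Qe^f$ to the indicator of an event $F$ gives
\begin{equation}\label{eq:dv}
P(F)\le \KL(P\|Q)+2Q(F).
\end{equation}

We rely on two known algorithms.

\begin{lemma}[MWU guarantee, see \cite{CL06}]\label{lem:mwu}
Consider $n$ options with adaptively chosen losses in $[0,1]$ over $B\le T$ days. Each day, pick an option with probability proportional to $\exp(-\sqrt{\Lambda/B}\cdot\text{its total loss so far})$. With high probability, on every prefix of the days, the regret to every option is $O(\sqrt{B\Lambda})$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{PR23}}]\label{lem:pr}
There is a constant $c_0$ such that for all $n'\le n$ and $\tau\le T$ there is an algorithm with the following properties. On each of $\tau$ days it names one of $n'$ experts and then sees their losses in $[0,1]$. It uses $\Lambda^{c_0}$ bits. On every fixed loss sequence, its regret is at most $\Lambda^{c_0}\sqrt{n'\tau}$ with probability at least $3/4$.
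\end{lemma}

This is the cited theorem with polylogarithmic space. It is stated there for sufficiently large $n'$ and $\tau$. If $n'$ is polylogarithmic one can use MWU instead, and if $\tau$ is bounded the claim is trivial.

\section{Algorithm}\label{sec:algo}
The goal of this section is the following theorem.

\begin{theorem}\label{thm:upper}
Let $2\le L\le n$ and $32\Lambda^2\le k\le n$, and put $K=\min\{L,k\}$. There is an algorithm that uses $\tilde O(k)$ bits and, against any adaptive adversary, with high probability has regret
\[
\tilde O\left(\sqrt{\frac{nT}{k}}+T\sqrt{\frac{nK}{k^3}}\right).
\]
\end{theorem}

We make two simplifications. We take $n$ to be a power of two, by duplicating experts. We also assume that all losses are in $\{0,1\}$. To arrange this, draw a uniform $\omega_t\in[0,1]$ each day and replace $c_t(u)$ by $\one[c_t(u)>\omega_t]$, regarding $\omega_t$ as part of the adversary's randomness. By Azuma's inequality and a union bound over the experts, with high probability this changes the regret by $O(\sqrt{T\Lambda})$.

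\subsection{Algorithm Description}
Let $B$ be the largest power of two with $B\le\min\{T,\,k^2/(32K\Lambda^2)\}$. For large enough constants $c_1,c_2$, set
\[
\lambda=\sqrt{nB/k},\qquad \rho=\lambda/B,\qquad q=\min\{1,c_1\Lambda/\lambda\},\qquad \mathsf{cap}=k\Lambda^{c_2}.
\]
We will prove a regret bound of $\tilde O(\rho T)$, so we may assume $\rho\le1$. The algorithm runs in \emph{phases} of at most $B$ days. Each phase is an execution of \cref{alg:phase} from an empty memory with fresh randomness. Within a phase, days are numbered from $1$.

\begin{algorithm}[ht!]
\caption{\label{alg:copy}\texttt{Copy}}
\begin{algorithmic}[1]
\For{day $t=1,\dots,B$}
\For{each dyadic $J\subseteq[B]$ that starts on day $t$, and each $r\in\{1,2,4,\dots,n\}$}
\State Start $\lceil8\Lambda\rceil$ independent runs $e$ of rank $r$ on $J$, with $w_e=1$ and $\eta_e=1/(2\sqrt{|J|})$
\EndFor
\State Let $i_e$ be the expert named today by the current run $e$
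\State Draw a current run $e$ with probability $\pi_e\propto\eta_ew_e$, and \emph{propose} the action $a_t(i_e)$
\State Observe the losses and let $\bar\ell_t=\sum_e\pi_e\ell_t(i_e)$
\State Set $w_e\gets w_e\big(1+\eta_e(\bar\ell_t-\ell_t(i_e))\big)$ for each current run $e$
\State Pass the losses to the current runs, and discard the runs whose interval ends today
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht!]
\caption{\label{alg:phase}\texttt{Phase}}
\begin{algorithmic}[1]
\State Start $k$ independent copies of \cref{alg:copy}
\For{day $t=1,\dots,B$}
\State Mark each token $(i,t-1)$, $i\in[n]$, independently with probability $q$, and store it if marked
\If{this would make the number of stored tokens and promoted experts exceed $\mathsf{cap}$}
\State Play an arbitrary action today and end the phase
\EndIf
\State Let $u_t$ be the proposal of a uniformly random copy \Comment{Base action}
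\State Choose a track by MWU, and \emph{play} its action as $z_t$
\State Observe the losses and update the copies, the tracks and the stored tokens
\State Promote every expert that has a stored token maturing today
\State Delete the stored tokens that are no longer alive
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Runs and copies (\cref{alg:copy})}
A \emph{run of rank $r$} on an interval $J$ draws a list of $n/r$ pairwise independent uniform experts, and executes the algorithm of \cref{lem:pr} on this list during $J$. The list consists of the values of a random affine function at $n/r$ fixed points of the field with $n$ elements, so it takes $2\log_2n$ bits to store. The weights $w_e$ are stored in floating point with $O(\Lambda)$ bits and rounded down. A copy has $O(\Lambda^3)$ current runs, so it uses $\tilde O(1)$ bits.

\paragraph{Tokens}
The \emph{lead} of expert $i$ over the base action on an interval $I$ is the integer
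\[
G_i(I)=\sum_{t\in I}\big(c_t(u_t)-\ell_t(i)\big).
\]

\begin{definition}[Tokens]\label{def:token}
A token is a pair $(i,s)$ with $i\in[n]$ and $0\le s<B$. It is \emph{alive} at time $t\ge s$ if
\[
\rho(t'-s)<G_i((s,t'])<\lambda\qquad\text{for all }t'\in(s,t].
\]
It \emph{matures} at time $t$ if it is alive at time $t-1$ and $G_i((s,t])\ge\lambda$.
\end{definition}

These notions apply to all tokens, marked or not. A stored token consists of $i$, $s$ and its current lead.

\paragraph{Tracks}
There is one track for each expert $i$. It plays $u_t$ up to and including the day on which $i$ is first promoted, and $a_t(i)$ on later days of the phase. The tracks of all unpromoted experts have the same total loss. So MWU on the $n$ tracks needs one shared counter, and one counter per promoted expert.

\subsection{Analysis of a phase}
By construction, the algorithm never uses more than $\tilde O(k)$ bits. We have to show that a phase has small regret and that it is unlikely to end early.

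Condition on everything that happened before the phase. We analyze the \emph{uncapped phase}, which ignores $\mathsf{cap}$ and lasts exactly $B$ days. If this goes past day $T$, we extend the input with zero losses. The real phase agrees with the uncapped one until the cap is exceeded.

\paragraph{Definition of failure}
Let $\ell_{(r)}(J)$ be the $r$-th smallest of the experts' total losses on $J$. For a copy $j$ and a dyadic interval $J$, we say that $(j,J)$ \emph{fails} if, for some power of two $r\le n$, every run of rank $r$ that copy $j$ started on $J$ has total loss greater than
\[
\ell_{(r)}(J)+\Lambda^{c_0}\sqrt{n|J|/r}.
\]
This event depends only on the losses during $J$ and the random bits of those runs.

Failure is rare if the losses are fixed in advance. The number $X$ of entries of a run's list that are among the best $r$ experts satisfies $\E X=1$ and $\E X^2\le2$, so $X>0$ with probability at least $1/2$. By \cref{lem:pr}, each run then meets the displayed bound with probability at least $3/8$. Hence, for fixed losses,
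\begin{equation}\label{eq:oblivious-fail}
\Pr[(j,J)\text{ fails}]\le\Lambda(5/8)^{8\Lambda}\le\frac1{64B}.
\end{equation}
The next lemma controls failures against an adaptive adversary.

\begin{lemma}\label{lem:failures}
The expected number of pairs $(j,J)$ that fail is at most $k/8$.
\end{lemma}

\begin{proof}
Fix a day $t$. Let $o_j$ be the proposal of copy $j$, and let $\nu(u)$ be the number of copies that propose $u$. Given the proposals, $u_t$ has law $P_t(u)=\nu(u)/k$. Define
\[
Q_{t,j}(u)=\Big(1-\frac1{k^2}\Big)\frac{\nu(u)-\one[o_j=u]}{k-1}+\frac1{k^2L}.
\]
This distribution depends only on the proposals of the copies other than $j$. If $\nu=\nu(u)\ge2$, then
\[
\sum_j\ln\frac{P_t(u)}{Q_{t,j}(u)}\le-k\ln\Big(1-\frac1{k^2}\Big)+k\ln\Big(1-\frac1k\Big)+\nu\ln\frac{\nu}{\nu-1}\le\frac2k-1+\frac{\nu}{\nu-1}\le\frac2k+\frac2\nu.
\]
If $\nu(u)=1$, the copy that proposes $u$ contributes at most $\ln(kL)$ to this sum, and the others contribute at most $2/k$ in total. At most $K$ actions are proposed. Multiplying by $\nu(u)/k$ and summing over them, we get
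\begin{equation}\label{eq:leak}
\sum_j\KL(P_t\|Q_{t,j})\le\frac2k+\frac Kk\big(2+\ln(kL)\big)\le\frac{2K\Lambda}k.
\end{equation}

Now fix $(j,J)$, and consider the modified experiment in which $u_t$ is drawn from $Q_{t,j}$ for $t\in J$, with all other rules unchanged. The copies affect the tokens, the tracks and the adversary only through the base actions. So in the modified experiment, the losses during $J$ are independent of the random bits of the runs that copy $j$ starts on $J$. In that experiment $(j,J)$ fails with probability at most $1/(64B)$, by \eqref{eq:oblivious-fail}.

The two experiments differ only in the conditional laws of $u_t$ for $t\in J$. By the chain rule, the divergence of the real experiment from the modified one is $\sum_{t\in J}\E\,\KL(P_t\|Q_{t,j})$, where the expectation is over the real experiment. Thus \eqref{eq:dv} gives
\[
\Pr[(j,J)\text{ fails}]\le\sum_{t\in J}\E\,\KL(P_t\|Q_{t,j})+\frac1{32B}.
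\]
There are at most $2B$ dyadic intervals, and each day lies in at most $\Lambda$ of them. By \eqref{eq:leak}, the expected number of failing pairs is at most $2BK\Lambda^2/k+k/16\le k/8$.
\end{proof}

We deduce that few experts can have a large lead. For an interval $I\subseteq[B]$, let $Y_i(I)$ be the maximum of $G_i(I')$ over all subintervals $I'\subseteq I$, including the empty one.

\begin{lemma}\label{lem:spread}
There is $R'=\Lambda^{O(1)}$ such that, with probability at least $3/4$, every interval $I\subseteq[B]$ satisfies
\[
\sum_{i=1}^nY_i(I)^2\le R'n|I|.
\]
\end{lemma}

\begin{proof}
Fix a copy $j$, and write $\bar\ell_{t,j}$ for its value of $\bar\ell_t$. We first compare the copy with its own runs. Since $\pi_e\propto\eta_ew_e$, the update does not increase the total weight of the current runs. So no weight ever exceeds the number of runs that the copy starts in the phase, which is $2^{O(\Lambda)}$. For a run $e$ on $J$, the inequality $\ln(1+x)\ge x-x^2$ for $x\ge-1/2$ then gives
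\[
\eta_e\sum_{t\in J}\big(\bar\ell_{t,j}-\ell_t(i_e)\big)-\eta_e^2|J|-1\le\ln w_e\le O(\Lambda),
\]
where $w_e$ is the final weight and the term $-1$ covers rounding. The copy's regret to $e$ on $J$ is therefore $O(\Lambda\sqrt{|J|})$.

Let $X_j(J)=\|v_+\|_2$, where $v_i=\sum_{t\in J}(\bar\ell_{t,j}-\ell_t(i))$. Suppose that $(j,J)$ does not fail. For any $r\in[n]$, consider the runs whose rank is the power of two in $(r/2,r]$. They show that the $r$-th largest coordinate of $v$ is at most
\[
\Lambda^{c_0}\sqrt{2n|J|/r}+O(\Lambda\sqrt{|J|}).
\]
Squaring and summing over $r$, we find that $X_j(J)\le R\sqrt{n|J|}$ for some $R=\Lambda^{O(1)}$. The same bound is trivial when $|J|=1$. In all other cases, $X_j(J)$ is at most the sum of its values on the two halves of $J$. By induction on $|J|$,
\[
X_j(J)\le R\sqrt{n|J|}\,\big(1+f_j(J)\big),
\]
where $f_j(J)$ is the number of dyadic $J'\subseteq J$ such that $(j,J')$ fails.

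By \cref{lem:failures}, with probability at least $7/8$ there are at most $k$ failing pairs. In that case $\frac1k\sum_jX_j(J)\le2R\sqrt{n|J|}$ for every dyadic $J$. The terms $c_t(u_t)-\frac1k\sum_j\bar\ell_{t,j}$ are bounded martingale differences, so with high probability their sum over each dyadic $J$ is $O(\sqrt{|J|\Lambda})$. Increase $R$ if necessary, and write $G(J)=(G_i(J))_{i\in[n]}$. By subadditivity, with probability at least $3/4$,
\[
\|G(J)_+\|_2\le3R\sqrt{n|J|}\qquad\text{for all dyadic }J.
\]

Finally, a subinterval of $I$ is a disjoint union of dyadic intervals, with at most two of each length. Hence
\[
Y_i(I)\le2\sum_h\Big(\sum_{J\subseteq I\text{ dyadic},\ |J|=2^h}\big(G_i(J)_+\big)^2\Big)^{1/2}.
\]
There are at most $\Lambda$ values of $h$, and for each of them the lengths of the intervals $J$ sum to at most $|I|$. The triangle inequality in $\ell_2$ gives $\big(\sum_iY_i(I)^2\big)^{1/2}\le6\Lambda R\sqrt{n|I|}$.
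\end{proof}

The next two lemmas use the following observation. Whether a token is alive or matures is determined by the input and the base actions. In the uncapped phase, the mark of a token has no effect on the input, on any action, or on any promotion until the token matures. We may therefore defer tossing the mark until then. In particular, given the input, the actions and the promotions up to time $t$, the marks of the tokens alive at time $t$ are still independent, each with probability $q$.

\begin{lemma}\label{lem:space}
With probability at least $1/2$, the uncapped phase never exceeds the cap.
\end{lemma}

\begin{proof}
Let $A_t$ be the number of tokens alive at time $t$. We first bound $A_t$ and the number of promoted experts on the event of \cref{lem:spread}.

A promoted expert has $Y_i([B])\ge\lambda$. So at most $R'nB/\lambda^2=R'k$ experts are promoted.

At most $n$ alive tokens have age $t-s=0$. Fix a power of two $\tau\le B$, and let $I=(t-2\tau,t]\cap[B]$. Suppose that expert $i$ has $d\ge1$ alive tokens with age in $[\tau,2\tau)$, and let $s_1<\dots<s_d$ be their starting times. Leads are integers, and the lead of an alive token is positive at all times after its start. So the lead of $i$ is at least $1$ on each of $(s_1,s_2],\dots,(s_d,t]$. This gives $d\le G_i((s_1,t])\le Y_i(I)$. We also have $Y_i(I)\ge G_i((s_1,t])>\rho\tau$, and hence $d\le Y_i(I)^2/(\rho\tau)$. Summing over $i$ and then over $\tau$,
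\[
A_t\le n+2\Lambda R'n/\rho\le3\Lambda R'n/\rho.
\]
Since $qn/\rho\le c_1\Lambda nB/\lambda^2=c_1\Lambda k$, we get $qA_t=\tilde O(k)$.

By the observation above, the number of stored tokens at time $t$ is conditionally binomial with parameters $A_t$ and $q$. With high probability it is at most $6qA_t+O(\Lambda)$ for every $t$. Together with \cref{lem:spread}, this proves the lemma if $c_2$ is large enough.
\end{proof}

\begin{lemma}\label{lem:regret}
With high probability, on every prefix of the uncapped phase, the regret to every expert is $O(\lambda+\sqrt{B\Lambda})$.
\end{lemma}

\begin{proof}
Fix an expert $i$, and reveal the marks of its tokens in the order in which they mature, breaking ties by starting time. The probability that $\lceil\lambda\rceil$ of them mature and that the first $\lceil\lambda\rceil$ are all unmarked is at most $(1-q)^{\lambda}\le e^{-c_1\Lambda}$. So with high probability, for all $i$ and $t$, if $i$ is unpromoted at time $t$ then fewer than $\lambda$ of its tokens have matured.

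Let $H(t)=G_i((0,t])-\rho t$. We claim that at least $H(t)-\lambda$ tokens of $i$ have matured by time $t$. For each integer $h$ with $0\le h\le H(t)-\lambda$, let $s_h$ be the last time $s\le t$ with $H(s)\le h$. It exists because $H(0)=0$, and it is less than $t$. As $H$ increases by at most $1$ per day, $H(s_h)\in(h-1,h]$, so the times $s_h$ are distinct. For every $t'\in(s_h,t]$ we have $H(t')>H(s_h)$, which is the lower inequality in \cref{def:token}. Moreover $G_i((s_h,t])\ge H(t)-H(s_h)\ge\lambda$. So the token $(i,s_h)$ has matured by time $t$, which proves the claim.

It follows that $G_i((0,t])<2\lambda+\rho B=3\lambda$ as long as $i$ is unpromoted. On every prefix, the loss of track $i$ therefore exceeds the loss of expert $i$ by at most $3\lambda+1$. Now apply \cref{lem:mwu} to the tracks.
\end{proof}

\begin{proof}[Proof of \cref{thm:upper}]
By \cref{lem:space}, conditionally on the past, each phase lasts $B$ days or reaches day $T$ with probability at least $1/2$. So with high probability there are $O(T/B+\Lambda)$ phases. A real phase is a prefix of an uncapped phase, followed by at most one arbitrary action. By \cref{lem:regret} and a union bound over the at most $T$ phases, each has regret $\tilde O(\lambda)$ to every expert; here we use $\lambda\ge\sqrt B$. Since $B\le T$, the total regret is
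\[
\tilde O\Big(\frac{T\lambda}B\Big)=\tilde O\Big(T\sqrt{\frac n{kB}}\Big).
\]
The theorem follows because $B\ge\frac12\min\{T,k^2/(32K\Lambda^2)\}$.
\end{proof}

\section{Lower Bound}\label{sec:lower}
\begin{theorem}\label{thm:lower}
Let $2\le L\le n$ and $1\le S\le n/500$. There is an adaptive adversary against which every algorithm with $S$ bits of memory has expected regret
\[
\Omega\left(\min\left\{T,\ \sqrt{\frac{nT}{S}}+T\sqrt{\frac{n\min\{L,S\}}{S^3}}\right\}\right).
\]
For $L=2$, the losses are those of binary prediction.
\end{theorem}

The adversary will not depend on the algorithm. We may thus fix the algorithm's random bits and assume that it is deterministic. The notation of this section is independent of \cref{sec:algo}.

\subsection{Adversary Description}
The adversary has integer parameters $D,N,B\ge1$ satisfying
\begin{equation}\label{eq:params}
D\le\min\{L/2,S\},\qquad D\mid N,\qquad N\le n/2,\qquad B\ge120^2N^2/D.
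\end{equation}
For binary prediction $D=1$, and the reader may wish to keep this case in mind. Set
\[
m=\Big\lfloor\frac n{2N}\Big\rfloor,\qquad\eps=\min\Big\{\frac14,\ \frac1{100}\sqrt{\frac n{BS}}\Big\},\qquad\eta=\frac18\sqrt{\frac DB}.
\]
Note that $mN\ge n/4$.

\paragraph{Actions and experts}
There are $D$ binary prediction \emph{games}, and game $\kappa$ has an outcome $y_{t,\kappa}\in\{\pm1\}$ on day $t$. For $\kappa\in[D]$ and $s\in\{\pm1\}$, the action $(\kappa,s)$ has loss $(1-sy_{t,\kappa})/2$. Any remaining actions have loss $1/2$. The \emph{gain} of an action is $1$ minus twice its loss. We encode the algorithm's action as a vector $\hat y_t\in\{0,\pm1\}^D$, equal to $s$ times the $\kappa$-th unit vector if it plays $(\kappa,s)$, and to zero otherwise. Its gain is then $\langle\hat y_t,y_t\rangle$.

There are $N$ \emph{groups} of experts. Group $b$ is assigned to a game $\kappa(b)$, with $N/D$ groups per game. Its experts are the triples $(b,j,s)$ with $j\in[m]$ and $s\in\{\pm1\}$. Each day the adversary draws bits $x_{t,b,j}\in\{\pm1\}$, and expert $(b,j,s)$ recommends $(\kappa(b),s\,x_{t,b,j})$. Any remaining experts copy expert $(1,1,1)$.

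At the very beginning, the adversary draws independent uniform \emph{secrets} $\sigma_b=(j_b,s_b)\in[m]\times\{\pm1\}$. We call $(b,j_b,s_b)$ the \emph{special expert} of group $b$, and $x_{t,b,j_b}$ its \emph{special bit}.

\paragraph{Epochs}
Time is cut into epochs of $B$ days, and days within an epoch are numbered from $1$. At the start of an epoch, the adversary draws fresh independent fair bits $\mu_b\in\{0,1\}$ and sets $\Gamma_{0,b}=0$ for each group. Group $b$ is \emph{active} if $\mu_b=1$. Let $\phi(x)=\max\{-1,\min\{1,x\}\}$. On day $t$ the adversary does the following.
\begin{enumerate}
\item It sets the \emph{quality} of group $b$ to $\theta_{t,b}=1-\phi(\eta\Gamma_{t-1,b})\in[0,2]$.
\item It draws independent uniform $p_{t,\kappa}\in[-1,1]$ for $\kappa\in[D]$.
\item Given these, it draws all outcomes and bits independently. The outcome $y_{t,\kappa}$ has mean $p_{t,\kappa}$. The special bit of group $b$ has mean
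\[
\beta_{t,b}=\eps\,\mu_b\,s_b\,\theta_{t,b}\,p_{t,\kappa(b)},
\]
and all other bits have mean zero.
\item After seeing the algorithm's action, it computes the \emph{scores}
\[
\psi_{t,b}=\frac{1-p_{t,\kappa(b)}^2}2\cdot s_b\,\hat y_{t,\kappa(b)}\cdot\frac{x_{t,b,j_b}}{1+\beta_{t,b}x_{t,b,j_b}},\qquad\Gamma_{t,b}=\Gamma_{t-1,b}+\psi_{t,b}.
\]
\end{enumerate}
On the fewer than $B$ days after the last full epoch, all outcomes and bits are independent and uniform. Everyone has expected gain zero on those days.

Since $|\beta_{t,b}|\le2\eps\le1/2$, we have $|\psi_{t,b}|\le|\hat y_{t,\kappa(b)}|$. The algorithm plays in at most one game, so on every day
\begin{equation}\label{eq:variance}
\sum_b\psi_{t,b}^2\le N/D.
\end{equation}

\subsection{Analysis of an epoch}
Fix an epoch. Let $v_t$ be the algorithm's state after day $t$, so that $v_0$ is its state at the start of the epoch. Let $\cF_t$ be the entire history up to the end of day $t$, including the secrets and the bits $\mu_b$. We begin with the algorithm's gain. This bound does not use the memory restriction.

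\begin{lemma}\label{lem:alg-gain}
The expected gain of the algorithm in the epoch is at most $\eps B/24$.
\end{lemma}

\begin{proof}
Condition on $\cF_{t-1}$, and let $F_\kappa(p)=\E[\hat y_{t,\kappa}\mid p_t=p]$. This is a polynomial in $p$. The action is a function of $v_{t-1}$ and the bits $x_t$, and these are independent of $y_t$ given $p_t$. Integrating by parts in $p_\kappa$, we obtain
\[
\E[\hat y_{t,\kappa}y_{t,\kappa}]=\E[p_\kappa F_\kappa(p)]=\E\Big[\frac{1-p_\kappa^2}2\,\frac{\partial F_\kappa}{\partial p_\kappa}(p)\Big].
\]
Given $p_t$, the density of $x_t$ relative to the uniform distribution is $\prod_b(1+\beta_{t,b}x_{t,b,j_b})$. Differentiating it gives
\[
\frac{\partial F_\kappa}{\partial p_\kappa}(p)=\sum_{b:\,\kappa(b)=\kappa}\eps\mu_bs_b\theta_{t,b}\,\E\Big[\hat y_{t,\kappa}\frac{x_{t,b,j_b}}{1+\beta_{t,b}x_{t,b,j_b}}\ \Big|\ p_t=p\Big].
\]
Summing over $\kappa$ and removing the conditioning, we get the fingerprinting identity
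\begin{equation}\label{eq:fingerprint}
\E\langle\hat y_t,y_t\rangle=\eps\sum_b\E[\mu_b\theta_{t,b}\psi_{t,b}].
\end{equation}

Let $\Psi(g)=\int_0^g(1-\phi(\eta x))\,dx$. Then $\Psi\le1/(2\eta)$ everywhere, $\Psi'$ is $\eta$-Lipschitz, and $\theta_{t,b}=\Psi'(\Gamma_{t-1,b})$. Hence
\[
\theta_{t,b}\psi_{t,b}\le\Psi(\Gamma_{t,b})-\Psi(\Gamma_{t-1,b})+\frac\eta2\psi_{t,b}^2.
\]
We sum this over the days and the active groups. By \eqref{eq:variance} and \eqref{eq:fingerprint}, the expected gain in the epoch is at most
\[
\eps\Big(\frac N{2\eta}+\frac{\eta BN}{2D}\Big)\le5\eps N\sqrt{B/D}\le\frac{\eps B}{24},
\]
where the last step uses \eqref{eq:params}.
\end{proof}

It remains to show that the special experts keep their quality. For this we show that the algorithm knows little about a typical secret.

\paragraph{Definition of the view}
Fix a group $b$. We describe an observer who is told about the other active groups and watches the algorithm's memory.
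\begin{itemize}
\item The initial view $V^b_0$ consists of $v_0$, the bits $\mu_{b'}$ for $b'\ne b$, and the secrets of the active groups $b'\ne b$.
\item On day $t$, the observer first receives $Z^b_t$, which consists of $p_t$, $y_t$ and the special bits of the active groups $b'\ne b$. It then receives the \emph{message} $M_t=(\hat y_t,v_t)$.
\end{itemize}
Let $V^b_t$ be everything received up to day $t$, and let $V^b=V^b_B$. The view $V^b_{t-1}$ determines $\theta_{t,b'}$ for each active $b'\ne b$. So the law of $Z^b_t$ given $\cF_{t-1}$ depends only on $V^b_{t-1}$.

Given $\cF_{t-1}$ and $Z^b_t$, the bits of $x_t$ that are not in $Z^b_t$ are independent. They are uniform, except that $x_{t,b,j_b}$ has mean $\beta_{t,b}$. Let $\E^\circ$ denote expectation when \emph{all} these bits are uniform, with $v_{t-1}$ and $Z^b_t$ held fixed. For $j\in[m]$ define
\[
q_t(M)=\E^\circ\one[M_t=M],\qquad r_{t,b,j}(M)=\E^\circ[x_{t,b,j}\mid M_t=M],\qquad w_{t,b,j}=\E^\circ[\hat y_{t,\kappa(b)}x_{t,b,j}].
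\]
These are determined by $V^b_{t-1}$ and $Z^b_t$. The true conditional density of the bits is $1+\beta_{t,b}x_{t,b,j_b}$, so
\begin{align}
\Pr[M_t=M\mid\cF_{t-1},Z^b_t]&=q_t(M)\big(1+\beta_{t,b}\,r_{t,b,j_b}(M)\big),\label{eq:message}\\
\E[\psi_{t,b}\mid\cF_{t-1},Z^b_t]&=s_b\,\frac{1-p_{t,\kappa(b)}^2}2\,w_{t,b,j_b}.\label{eq:score}
\end{align}

Let $P_b$ be the law of $(\sigma_b,V^b)$ given $\mu_b=1$. Let $Q_b$ be the law in which $V^b$ has its true distribution given $\mu_b=0$, and $\sigma_b$ is uniform and independent of $V^b$.

\begin{lemma}\label{lem:hidden}
If $H(v_0)\le(N\ln2)/200$, then $\frac1N\sum_b\TV(P_b,Q_b)\le0.14$.
\end{lemma}

\begin{proof}
Let $\tilde P_b$ be the law of $(\sigma_b,V^b)$ when $\sigma_b$ and $V^b_0$ are drawn independently from their marginals, and the epoch is then played with $\mu_b=1$. Playing it with $\mu_b=0$ instead gives $Q_b$, because the secret of an inactive group has no effect on the view. We compare $P_b$ with $\tilde P_b$, and then $\tilde P_b$ with $Q_b$.

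\emph{Information from earlier epochs.} The bit $\mu_b$ is independent of $(\sigma_b,V^b_0)$. The laws $P_b$ and $\tilde P_b$ agree conditionally on this pair,so $\KL(P_b\|\tilde P_b)=I(\sigma_b;V^b_0)$. For a fixed set $A\subseteq[N]$, independence of the secrets gives
\[
\sum_{b\notin A}I(\sigma_b;v_0,\sigma_A)\le I(\sigma_{[N]\setminus A};v_0,\sigma_A)=I(\sigma_{[N]\setminus A};v_0\mid\sigma_A)\le H(v_0).
\]
Now let $A$ be the set of active groups, which is uniform and independent of $(\sigma,v_0)$. The expectation of the left side over $A$ is $\frac12\sum_bI(\sigma_b;V^b_0)$. Therefore
\begin{equation}\label{eq:old}
\frac1N\sum_b\KL(P_b\|\tilde P_b)\le\frac{2H(v_0)}N\le\frac{\ln2}{100}.
\end{equation}

\emph{Information from this epoch.} We apply the chain rule to $\KL(Q_b\|\tilde P_b)$. The two laws agree on $(\sigma_b,V^b_0)$ and on the conditional law of each $Z^b_t$. Given $(\sigma_b,V^b_{t-1},Z^b_t)$, the message has law $q_t$ under $Q_b$. By \eqref{eq:message}, under $\tilde P_b$ it has law $q_t(1+\bar\beta r_{t,b,j_b})$. Here $\bar\beta$ is the conditional expectation of $\beta_{t,b}$, so $|\bar\beta|\le2\eps\le1/2$. We have $-\ln(1+x)\le-x+x^2$ for $x\ge-1/2$, and $r_{t,b,j}$ has mean zero under $q_t$. So the divergence between these two laws is at most $4\eps^2\,\E_{M\sim q_t}\,r_{t,b,j_b}(M)^2$. Under $Q_b$, the index $j_b$ is uniform and independent of the view. Hence
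\begin{equation}\label{eq:chain}
\KL(Q_b\|\tilde P_b)\le\frac{4\eps^2}m\sum_t\E\Big[\sum_jr_{t,b,j}(M_t)^2\ \Big|\ \mu_b=0\Big]=\frac{8\eps^2}m\sum_t\E\Big[(1-\mu_b)\sum_jr_{t,b,j}(M_t)^2\Big],
\end{equation}
where the expectations are over the real experiment.

For all inactive $b$, the tuple $Z^b_t$ is the same; call it $Z_t$. Condition on $\cF_{t-1}$ and $Z_t$. The bits of the inactive groups are then independent and uniform, and for such a group $r_{t,b,j}(M_t)$ is the conditional mean of $x_{t,b,j}$ given $M_t$. By Pinsker's inequality and independence, under this conditioning
\[
\sum_{b\text{ inactive}}\sum_j\E\,r_{t,b,j}(M_t)^2\le2\sum_{b\text{ inactive}}\sum_jI(x_{t,b,j};M_t)\le2H(M_t)\le4S.
\]
The last step holds because $M_t$ takes at most $(2D+1)2^S$ values and $D\le S$. Summing \eqref{eq:chain} over $b$, we get
\begin{equation}\label{eq:new}
\frac1N\sum_b\KL(Q_b\|\tilde P_b)\le\frac{32\eps^2BS}{mN}\le\frac{128\eps^2BS}n\le0.0128.
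\end{equation}

By Pinsker's and Jensen's inequalities, \eqref{eq:old} and \eqref{eq:new} bound the averages of $\TV(P_b,\tilde P_b)$ and $\TV(\tilde P_b,Q_b)$ by $0.06$ and $0.08$ respectively.
\end{proof}

\begin{lemma}\label{lem:expert-gain}
If $H(v_0)\le(N\ln2)/200$, then the expected gain in the epoch of the special experts, averaged over the $N$ groups, is at least $\eps B/12$.
\end{lemma}

\begin{proof}
Write $\Gamma_{t,b}=s_bW_{t,b,j_b}+\Xi_{t,b}$, where
\[
W_{t,b,j}=\sum_{t'\le t}\frac{1-p_{t',\kappa(b)}^2}2\,w_{t',b,j}.
\]
The vector $(W_{t,b,j})_{j\in[m]}$ is a function of $V^b$. By \eqref{eq:score}, $\Xi_{t,b}$ is a martingale with $\E\,\Xi_{t,b}^2\le\E\sum_{t'\le t}\psi_{t',b}^2$. By Jensen's inequality and \eqref{eq:variance},
\[
\frac1N\sum_b\E\big[\eta|\Xi_{t,b}|\ \big|\ \mu_b=1\big]\le\eta\Big(\frac2N\sum_b\E\,\Xi_{t,b}^2\Big)^{1/2}\le\eta\sqrt{2B/D}\le0.18.
\]

The quantity $\phi(\eta s_bW_{t,b,j_b})$ is a function of $(\sigma_b,V^b)$ with values in $[-1,1]$. It has mean zero under $Q_b$, because $\phi$ is odd and $s_b$ is an independent uniform sign. So its mean under $P_b$ is at most $2\,\TV(P_b,Q_b)$. Since $\phi$ is $1$-Lipschitz, \cref{lem:hidden} shows that for every day $t$,
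\[
\frac1N\sum_b\E[\theta_{t,b}\mid\mu_b=1]\ge1-2\cdot0.14-0.18\ge\frac12.
\]
Given $\cF_{t-1}$, the expected gain of the special expert of group $b$ on day $t$ is
\[
\E[s_bx_{t,b,j_b}y_{t,\kappa(b)}\mid\cF_{t-1}]=\eps\mu_b\theta_{t,b}\,\E[p_{t,\kappa(b)}^2]=\frac{\eps\mu_b\theta_{t,b}}3.
\]
Its expectation, averaged over $b$, is at least $\frac\eps3\cdot\frac12\cdot\frac12=\frac\eps{12}$.
\end{proof}

\subsubsection{Setting the parameters}
\begin{proof}[Proof of \cref{thm:lower}]
The special experts are the same in all epochs, and the best expert gains at least as much as their average. Suppose that $B\le T$ and that the entropy condition holds in every epoch. Then \cref{lem:alg-gain,lem:expert-gain} show that the expected regret is at least
\begin{equation}\label{eq:final}
\Big\lfloor\frac TB\Big\rfloor\cdot\frac12\Big(\frac{\eps B}{12}-\frac{\eps B}{24}\Big)\ge\frac{\eps T}{96}=\Omega\Big(\min\Big\{T,\ T\sqrt{\frac n{BS}}\Big\}\Big).
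\end{equation}

Let $D^*=\min\{\lfloor L/2\rfloor,S\}$. Let $N^*$ be the least multiple of $D^*$ that is at least $200S$, so that $N^*\le201S\le n/2$. Put
\[
B^*=\lceil120^2(N^*)^2/D^*\rceil=\Theta\big(S^2/\min\{L,S\}\big).
\]
If $T\ge B^*$, we use the parameters $D^*,N^*,B^*$. The entropy condition holds because $H(v_0)\le S\ln2$. If $120^2\le T<B^*$, we use $D=N=1$ and $B=T$. There is then a single epoch, and $H(v_0)=0$. In both cases \eqref{eq:params} holds and $B=\min\{T,B^*\}$, so \eqref{eq:final} is the claimed bound.

If $T<120^2$, take one game with independent uniform outcomes, and two experts that always predict $+1$ and $-1$. The expected regret is $\frac12\E|\sum_ty_t|\ge\frac12$, which is $\Omega(T)$.
\end{proof}

\section{Putting Everything Together}\label{sec:together}
\mainthm*

\begin{proof}
The lower bound is \cref{thm:lower}. For the upper bound, let $c$ be a constant such that the algorithm of \cref{thm:upper} uses at most $k\Lambda^c$ bits, and take $k=\lfloor S/\Lambda^c\rfloor$. If $C$ is large enough, then $32\Lambda^2\le k\le n$. Since $K\le\min\{L,S\}$ and $S=\tilde O(k)$, with high probability the regret is
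\[
\tilde O\left(\sqrt{nT/S}+T\sqrt{n\min\{L,S\}/S^3}\right).
\]
The regret never exceeds $T$, so the same bound holds in expectation.
\end{proof}

\cref{cor:binary} is the case $L=2$. Its assumption on $T$ gives $n/(\eps^2T)\le(n/\eps^2)^{1/3}$, so the second term of the regret determines the space. Its assumption on $\eps$ keeps that space below $n/500$ for large $n$.

\begin{remark}
An algorithm that must name an expert $i_t$ can be run in our model by playing $a_t(i_t)$, and an adversary who hears $i_t$ can compute this action. So \cref{thm:lower} with $L=n$ applies to the model of \cite{PR23} as well. It shows that their adaptive algorithm is optimal up to logarithmic factors in that model. The cube root in \cref{cor:binary} is thus due entirely to the small number of possible predictions. We have not tried to optimize the logarithmic factors in \cref{thm:upper}.
\end{remark}

\end{document}
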